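\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Sq}{\mathbb S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Wc}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Every complex H\'enon map mixes at the rate given by its pressure, down to the rate $1/d$}
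\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a complex H\'enon map of degree $d$ and $P$ its geometric pressure function. For $\Cc^\gamma$ observables, the best exponential rate of mixing of any order of the measure of maximal entropy is exactly $e^{P(\gamma)}/d$ when $P(\gamma)\geq0$, and is at most $1/d$ otherwise. No hyperbolicity is assumed. The formula can fail when $P(\gamma)<0$.
\end{abstract}

\maketitle

\noindent{\bf Notation.}
We write $\langle\cdot,\cdot\rangle$ for the duality between currents and forms, $\dd$ for the exterior derivative and $\D$ for the unit disc. We normalize $\ddc=\frac i\pi\partial\dbar$. Observables and $(1,1)$-forms are real. The norm of $L^p(\C^2)$ is $\|\cdot\|_p$, and $H^k$ is the $L^2$ Sobolev space of order $k$. The constants hidden in $\lesssim$ and $O(\cdot)$ may depend on $f$ and on the exponents and compact sets that have been fixed.

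\section{Introduction}

A complex H\'enon map $f$ of degree $d\geq 2$ has a unique measure of maximal entropy $\mu$ \cite{BLS93,BS91,Sib99}. The correlations of H\"older observables with respect to $\mu$ decay exponentially, whether or not $f$ is hyperbolic. The aim of this paper is to compute the rate of this decay.

\begin{definition}\label{d:rate}
Let $\gamma>0$ and let $\kappa\geq1$ be an integer. The \emph{mixing rate} $\theta_\kappa(\gamma)$ is the infimum of the numbers $\theta>0$ for which there is a constant $C$ such that
\[
\Big|\Big\langle\mu,\prod_{j=0}^\kappa g_j\circ f^{n_j}\Big\rangle-\prod_{j=0}^\kappa\langle\mu,g_j\rangle\Big|
\leq C\,\theta^{\min_j(n_{j+1}-n_j)}\prod_{j=0}^\kappa\|g_j\|_{\Cc^\gamma}
\]
for all $g_0,\dots,g_\kappa\in\Cc^\gamma(\C^2)$ and all integers $0=n_0\leq\dots\leq n_\kappa$.
\end{definition}

Dinh \cite{Din05} proved that $\theta_1(\gamma)<1$. Bianchi and Dinh \cite{BD} treated all orders and obtained
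\[
\theta_\kappa(\gamma)\leq d^{-(\gamma/2)^{\kappa+1}/2}\qquad\text{for }0<\gamma\leq2 .
\]
De Th\'elin and Vigny \cite{DV} extended the mixing of all orders to generic birational maps. Vergamini and Wu \cite{VW} extended it to plurisubharmonic (p.s.h.) observables, with the rate $d^{-1/2}$ for bounded ones. A quantitative Pesin theory for $\mu$ has recently been developed in \cite{DDK}. In \cite{BD,Din05}, H\"older observables are reached by interpolation from $\Cc^2$. Even if one starts from the rate $1/d$ for $\Cc^2$ observables, interpolation yields no more than $d^{-\gamma/2}$. We will see that, for $0<\gamma<2$, this is never the true rate.

\medskip

We call \emph{saddle measure} an ergodic invariant probability measure $\nu$ whose Lyapunov exponents satisfy $\chi^+_\nu>0>\chi^-_\nu$. Let $h_\nu$ be its entropy and put $\chi_\nu:=\min(\chi^+_\nu,-\chi^-_\nu)$. Define, for $t\geq0$,
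\[
P(t):=\sup_\nu\,(h_\nu-t\chi_\nu)\qquad\text{and}\qquad\delta:=\sup_\nu\frac{h_\nu}{\chi_\nu},
\]
where $\nu$ runs over the saddle measures. The \emph{pressure} $P$ is convex, continuous and non-increasing, with $P(0)=\log d$ and $P(\delta)=0$. Since $h_\nu\leq 2\chi_\nu$ by Ruelle's inequality, we have $0<\delta\leq2$.

\begin{theorem}\label{t:main}
Let $f$ be a complex H\'enon map of degree $d$. For every $\gamma>0$ and every $\kappa\geq1$,
\[
\frac{e^{P(\gamma)}}{d}\ \leq\ \theta_\kappa(\gamma)\ \leq\ \frac{\max(e^{P(\gamma)},1)}{d}.
\]
In particular, $\theta_\kappa(\gamma)=e^{P(\gamma)}/d$ for $0<\gamma\leq\delta$, and $\theta_\kappa(\gamma)\leq1/d$ for $\gamma\geq\delta$.
\end{theorem}

When the Julia set is connected, we have $\chi_\mu=\log d$ by \cite{BS98}. Then $\delta\geq1$, and the theorem gives the exact rate for all $0<\gamma\leq1$. In general $\chi_\mu\geq\log d$ by \cite{BS92}, and this leads to the following comparison with interpolation.

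\begin{corollary}\label{c:strict}
For every complex H\'enon map and every $\kappa\geq1$, we have
\[
\theta_\kappa(\gamma)<d^{-\gamma/2}\quad\text{for all }0<\gamma<2,
\qquad\text{and}\qquad
\theta_\kappa(\gamma)=e^{-\gamma\chi_\mu+o(\gamma)}\quad\text{as }\gamma\to0.
\]
\end{corollary}

It is natural to ask whether $\theta_\kappa(\gamma)=e^{P(\gamma)}/d$ holds without restriction. The next result shows that this is false for each $\gamma>1$, and that the number $1$ in the upper bound cannot then be replaced by a smaller constant.

\begin{proposition}\label{p:floor}
For all $\gamma>1$ and $\eps>0$, there is a H\'enon map of degree $2$ such that $e^{P(\gamma)}/2\leq2^{-\gamma}+\eps$ and $\theta_1(\gamma)\geq1/2-\eps$.
\end{proposition}

We do not determine the rate when $P(\gamma)<0$, see Remark \ref{r:open}.

For uniformly expanding or hyperbolic maps, pressures of this type are known to govern the essential spectrum of transfer operators \cite{BT08,CI91,GLa03}. Theorem \ref{t:main} differs from these results in two ways. It allows tangencies and neutral points, and it excludes any slower decay that could come from isolated eigenvalues.

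\medskip

The proof of the upper bound has three parts. We first show that, for smooth $(1,1)$-forms $\alpha$ and $\beta$, the pairing $\langle\alpha,(f^n)^*\beta\rangle$ equals its leading term, of size $d^n$, up to a subexponential error. The reason is that $f$ preserves the $L^1$ norm of $(2,2)$-forms and the $L^2$ norm of $(2,0)$-forms, and these two norms almost control $\dd\beta$. This step is related to the energy of Forn\ae ss and Sibony \cite{FS05} and to the cohomological study of resonances, see \cite{Gal}.

Next, we cut a holomorphic disc into squares whose first $n$ images stay bounded, in the manner of Yomdin \cite{Yom87}. We bound the sum of the $\gamma$-th powers of their sides in terms of $P(\gamma)$. This uses a Markov chain on discs modelled on those of Furstenberg \cite{Fur08}, together with Misiurewicz's argument for the variational principle \cite{Mis76}. The idea that periods without expansion should not contribute to the entropy comes from \cite{Bur24,BCS22}.

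Finally, we test forms against H\"older functions on discs, as Gou\"ezel and Liverani \cite{GL06} do on admissible leaves. An inequality of Lasota--Yorke type, applied once to $f$ and once to $f^{-1}$, then combines the first two parts. The lower bound is obtained from Pesin charts.

\section{H\'enon maps and iteration of smooth forms}\label{s:forms}

The following facts can be found in \cite{BLS93,BS91,BS92,FM89,Sib99}. After a polynomial change of coordinates, $f$ is a composition of maps
\begin{equation}\label{e:elem}
(z,w)\mapsto(q(z)-cw,z),\qquad \deg q\geq2,\quad c\neq0.
\end{equation}
Exchanging $z$ and $w$ puts $f^{-1}$ in the same form, so each statement below has a counterpart for $f^{-1}$.

The Green functions $G^\pm\geq0$ are p.s.h.\ and locally H\"older continuous. They are pluriharmonic where they are positive, and $G^\pm\circ f^{\pm1}=d\,G^\pm$. We have $\mu=T_+\wedge T_-$ with $T_\pm:=\ddc G^\pm$. The sets
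\[
W_A:=\{G^+\leq A,\ G^-\leq A\}
\]
are compact and exhaust $\C^2$, and $K:=W_0$ carries all invariant probability measures. An orbit segment with both ends in $W_A$ is contained in $W_A$. Hence, for a function or a form $\Phi$ supported in a ball $W$, we have
\begin{equation}\label{e:crude}
\|(f^n)^*\Phi\|_{\Cc^\gamma(W)}\leq C_W^{|n|}\|\Phi\|_{\Cc^\gamma}\qquad\text{for }n\in\mathbb Z,\ 0\leq\gamma\leq1.
\end{equation}

For $R$ large, set $B:=\{|z|<R,\ |w|<R\}$ and $V^+:=\{|z|>R/2,\ |w|<2|z|\}$. Then $f(V^+)\subset V^+$, $f(B)\subset B\cup V^+$, and $G^+-\log|z|$ is bounded on $V^+$. Fix a smooth subharmonic function $v$ on $\C$, equal to $\log|\cdot|$ outside $\D$, and put
\[
\Omega_+:=\ddc v(z),\quad\Omega_-:=\ddc v(w),\quad G_n^+:=d^{-n}v(z\circ f^n),\quad G_n^-:=d^{-n}v(w\circ f^{-n}).
\]
Since $v(z)-G^+$ is bounded on $B\cup V^+$ and $R$ is arbitrary,
\begin{equation}\label{e:green}
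G_n^\pm=G^\pm+O(d^{-n})\quad\text{on every compact set.}
\end{equation}
For compactly supported continuous $(1,1)$-forms $\alpha$ and $\beta$, define
\[
I_n(\alpha,\beta):=\langle\alpha,(f^n)^*\beta\rangle-d^n\langle\alpha,T_+\rangle\langle\beta,T_-\rangle .
\]
This quantity is unchanged if we exchange both $f$ with $f^{-1}$ and $\alpha$ with $\beta$.

\medskip

Let $0<s<1$, and define $1<p<2<p^*$ by $2-2/p=1-2/p^*=s$. Denote by $C_z$ and $C_w$ the Cauchy transforms in $z$ and in $w$, that is, the convolutions with $1/(\pi z)$ and $1/(\pi w)$ in one variable. For a smooth compactly supported $(1,1)$-form $\beta$, write
\[
\partial\beta=(a\,\dd\bar z+b\,\dd\bar w)\wedge\dd z\wedge\dd w,\qquad
\eta:=C_za,\quad\eta':=C_wb,\quad\lambda:=\partial_{\bar z}b-\partial_{\bar w}a,
\]
and set
\[
N(\beta):=\|\eta\|_{p^*}+\|\eta'\|_{p^*}+\|\lambda\|_p,\qquad
\|\beta\|_*:=N(\beta)+\big\||x|^{-2}*|\beta|\big\|_\infty .
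\]
Up to a constant factor, $\lambda$ is the density of $\ddc\beta$. As $\beta$ is real, the coefficients of $\dd\beta$ are first derivatives of $\eta$, $\eta'$ and their conjugates. In particular, $\|\dd\beta\|_{H^{-1}(B)}\lesssim N(\beta)$.

\begin{lemma}\label{l:N}
There is a constant $L\geq1$, depending only on $f$, such that
\[
N((f^{\pm n})^*\beta)\lesssim(n+1)L^{sn}N(\beta)\quad\text{for all }n\geq0.
\]
\end{lemma}

\begin{proof}
We have $\eta'-\eta=C_zC_w\lambda$. Since $1/p^*=1/p-1/2$, the Cauchy transform maps $L^p(\C)$ to $L^{p^*}(\C)$ by the Hardy--Littlewood--Sobolev inequality. Using this in each variable, together with Minkowski's inequality, we get $\|\eta'-\eta\|_{p^*}\leq C\|\lambda\|_p$.

Let $g$ be the map \eqref{e:elem}, and mark with a tilde the functions attached to $g^*\beta$. We have $g^*(\dd z\wedge\dd w)=c\,\dd z\wedge\dd w$, hence $\tilde b=-|c|^2a\circ g$ and $\tilde\lambda=|c|^2\lambda\circ g$. The function $c\,\eta\circ g$ has $\bar w$-derivative $\tilde b$ and tends to $0$ as $w\to\infty$, so it equals $\tilde\eta'$. The real Jacobian of $g$ is $|c|^2$. Therefore
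\[
\|\tilde\lambda\|_p=|c|^s\|\lambda\|_p,\qquad\|\tilde\eta'\|_{p^*}=|c|^s\|\eta\|_{p^*},\qquad
\|\tilde\eta\|_{p^*}\leq|c|^s\big(\|\eta\|_{p^*}+C\|\lambda\|_p\big).
\]
Iterating these relations gives the estimate for $f^n$. The one for $f^{-n}$ follows because $N$ is symmetric in $z$ and $w$.
\end{proof}

We say that a form on $B\cup V^+$ is \emph{vertical} if it vanishes on $V^+$. The form $\Omega_+$ is vertical. The operator $f^*$ preserves vertical forms and is bounded on them for the norm of $L^2(B)$.

\begin{lemma}\label{l:deRham}
{\rm (i)} For every smooth vertical $2$-form $\beta$, there is a vertical $2$-form $\xi$ with $\dd\xi=\dd\beta$ and $\|\xi\|_{L^2(B)}\lesssim\|\dd\beta\|_{H^{-1}(B)}$.

{\rm (ii)} Every closed vertical $2$-form $\zeta$ in $L^2(B)$ can be written as $c\,\Omega_++\dd\tau$, with $\tau$ vertical and $|c|+\|\tau\|_{H^1(B)}\lesssim\|\zeta\|_{L^2(B)}$.
\end{lemma}

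\begin{proof}
On a bounded Lipschitz domain, the complex $H^{k+1}\xrightarrow{\dd}H^k\xrightarrow{\dd}H^{k-1}$ of Sobolev forms has, for every $k$, the same cohomology as the complex of forms smooth up to the boundary \cite[Theorem 1.1]{CM10}. By the open mapping theorem, primitives can be chosen with controlled norms. We apply this to $B$, which is contractible, and to $B':=B\cap V^+$, which is the product of an annulus and a disc. We use a bar to denote a bounded Sobolev extension from $B'$ to $B$.

(i) Solve $\dd\xi'=\dd\beta$ with $\xi'\in L^2(B)$. On $B'$, the $2$-form $\xi'$ is closed, so it equals $\dd\tau$ with $\tau\in H^1(B')$. Take $\xi:=\xi'-\dd\bar\tau$.

(ii) Write $\zeta=\dd\tau'$ with $\tau'\in H^1(B)$. On $B'$, the $1$-form $\tau'$ is closed, so it equals $c\,\dd^cv(z)+\dd u$ with $u\in H^2(B')$. Take $\tau:=\tau'-c\,\dd^cv(z)-\dd\bar u$.
\end{proof}

\begin{proposition}\label{p:smooth}
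Let $W$ be a compact set and $\eps>0$. If $s$ is small enough, then
\[
|I_n(\alpha,\beta)|\lesssim e^{\eps n}\|\alpha\|_*\|\beta\|_*
\]
for all $n\geq0$ and all smooth $(1,1)$-forms $\alpha,\beta$ supported in $W$.
\end{proposition}

\begin{proof}
Assume that $\|\alpha\|_*,\|\beta\|_*\leq1$. We first reduce to forms which are bounded in $L^2$. Write $\beta=i\sum\beta_{jk}\,\dd z_j\wedge\dd\bar z_k$ with $(z_1,z_2)=(z,w)$, and let $D:=\partial_1\dbar_1+\partial_2\dbar_2$. Let $U$ be the solution of $DU=\beta_{11}+\beta_{22}$ vanishing at infinity. Then $\|U\|_\infty\lesssim1$ and
\[
D(\beta_{jk}-\partial_j\dbar_kU)=\sum_l\partial_l(\dbar_l\beta_{jk}-\dbar_k\beta_{jl})+\sum_l\dbar_k(\partial_l\beta_{jl}-\partial_j\beta_{ll}).
\]
Each bracket on the right is a constant multiple of a coefficient of $\dd\beta$. So the right-hand side is a combination of second derivatives of $\eta,\eta'$ and their conjugates. The Calder\'on--Zygmund inequality gives $\|\beta-i\partial\dbar U\|_{p^*}\lesssim1$.

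Let $\psi$ be a cut-off function equal to $1$ near $W$. Since $U$ is harmonic outside $W$, the form $\beta':=\beta-i\partial\dbar(\psi U)$ satisfies $\|\beta'\|_2\lesssim1$, and $N(\beta')=N(\beta)$. Moreover,
\[
|I_n(\alpha,\beta-\beta')|=|\langle i\partial\dbar\alpha,(\psi U)\circ f^n\rangle|\lesssim1 .
\]
We treat $\alpha$ in the same way. After enlarging $W$, we can therefore work under the sole assumption that $N(\alpha)$, $N(\beta)$, $\|\alpha\|_2$ and $\|\beta\|_2$ are bounded.

\medskip

Choose $R$ so that $W\subset\frac12B$. The forms $\beta_j:=(f^j)^*\beta$ are vertical. The forms $\alpha_j:=(f^j)_*\alpha$ are supported in $B\cup V^+$, and by symmetry they vanish on $B\cap\{|w|>R/2\}$. With $M_j:=(j+1)L^{sj}$, Lemma \ref{l:N} gives
\[
\|\dd\alpha_j\|_{H^{-1}(B)}+\|\dd\beta_j\|_{H^{-1}(B)}\lesssim M_j .
\]
Set $\xi_0:=\beta$ and, for $j\geq1$, let $\xi_j$ be given by Lemma \ref{l:deRham}(i) applied to $\beta_j$. The vertical form $f^*\xi_{j-1}-\xi_j$ is closed. So it equals $c_j\Omega_++\dd\tau_j$, with $\tau_j$ vertical and $|c_j|+\|\tau_j\|_{H^1(B)}\lesssim M_j$. By induction,
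\begin{equation}\label{e:telescope}
\beta_n=\xi_n+\sum_{j=1}^n(f^{n-j})^*(c_j\Omega_++\dd\tau_j)\quad\text{on }B .
\end{equation}

We pair this identity with $\alpha$. We have $|\langle\xi_n,\alpha\rangle|\lesssim M_n$ and, by \eqref{e:green},
\[
\langle(f^k)^*\Omega_+,\alpha\rangle=d^k\langle G_k^+,\ddc\alpha\rangle=d^k\langle\alpha,T_+\rangle+O(1).
\]
Let $\psi_1(w)$ be a cut-off function on $\{|w|<R\}$, equal to $1$ near $\{|w|\leq R/2\}$. Then $\psi_1\tau_j$ has compact support in $B$, and
\[
|\langle(f^k)^*\dd\tau_j,\alpha\rangle|=\Big|\int_B\dd\tau_j\wedge\alpha_k\Big|=\Big|\int_B\psi_1\tau_j\wedge\dd\alpha_k\Big|\lesssim M_jM_k .
\]
Take $s$ such that $L^{2s}<\min(e^\eps,d)$, and let $c:=\sum_{j\geq1}c_jd^{-j}$. Since $|\langle\alpha,T_+\rangle|\lesssim1$, we obtain
\[
\langle\alpha,\beta_n\rangle=c\,d^n\langle\alpha,T_+\rangle+O\big((n+1)M_n^2\big).
\]

It remains to identify $c$. We integrate \eqref{e:telescope} against $\Omega_-$ on $B$. The terms containing $\dd\tau_j$ vanish by Stokes' formula. We have $\int_B(f^k)^*\Omega_+\wedge\Omega_-=d^k$, because $z\circ f^k$ has degree $d^k$ on horizontal lines. The left-hand side gives $d^n\langle\beta,\ddc G_n^-\rangle$. Dividing by $d^n$ and letting $n\to\infty$, we find $c=\langle\beta,T_-\rangle$.
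\end{proof}

\section{Holomorphic discs and the pressure function}\label{s:pressure}

Let $\Sq\subset\C$ be the closed square of side $1$ centred at $0$, and $\Sigma$ the interior of $3\Sq$. For a square $Q$, we denote by $\ell(Q)$ its side and by $tQ$ the concentric square of side $t\ell(Q)$. We let $\varphi_Q$ be the map $u\mapsto\ell(Q)u+\mathrm{const}$ sending $\Sq$ onto $Q$. A \emph{disc in} a set $W$ is a holomorphic map $\sigma\colon\Sigma\to W$. It need not be injective and may be constant.

Let $A\geq1$ be an integer power of $d$, and let $\sigma$ be a disc in $W_A$. A closed dyadic subsquare $Q$ of $\Sq$ is \emph{$n$-good} if $G^+\circ\sigma\leq Ad^{-n}$ on $\varphi_Q(\Sigma)$. Let $\Wc_n(\sigma)$ be the family of those maximal $n$-good squares which meet
\[
E_n(\sigma):=\{u\in\Sq: G^+(\sigma(u))\leq Ad^{-n}/2\}.
\]

\begin{lemma}\label{l:whitney}
\begin{enumerate}
\item[{\rm (i)}] The squares of $\Wc_n(\sigma)$ have disjoint interiors and cover $E_n(\sigma)$. Their sides are at least $\ell_n$, for some $\ell_n>0$ independent of $\sigma$.
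\item[{\rm (ii)}] For $Q\in\Wc_n(\sigma)$ and $0\leq j\leq n$, the map $f^j\circ\sigma\circ\varphi_Q$ is a disc in $W_A$. The family $\Wc_{n+m}(\sigma)$ consists of the squares $\varphi_Q(Q')$ with $Q\in\Wc_n(\sigma)$ and $Q'\in\Wc_m(f^n\circ\sigma\circ\varphi_Q)$.
\item[{\rm (iii)}] If $\Wc_n(\sigma)$ contains a square of side at most $1/4$, then the oscillation of $G^+\circ\sigma$ on $2\Sq$ is at least $Ad^{-n}/2$.
\item[{\rm (iv)}] There are smooth functions $\rho_Q$, $Q\in\Wc_n(\sigma)$, supported in $\frac54Q$, such that $\sum\rho_Q=1$ on $E_n(\sigma)$ and $\|\rho_Q\circ\varphi_Q\|_{\Cc^2}$ is bounded by an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $G^+\circ\sigma$ are equicontinuous on $2\Sq$, so every small enough square meeting $E_n(\sigma)$ is $n$-good. This gives (i). Assertion (ii) follows from $G^\pm\circ f=d^{\pm1}G^\pm$ and the fact that $(n+m)$-good squares are $n$-good. In (iii), the parent $\widehat Q$ of the square meets $E_n(\sigma)$, is not $n$-good, and satisfies $3\widehat Q\subset2\Sq$.

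For (iv), suppose that $Q_1,Q_2\in\Wc_n(\sigma)$ and that $\frac54Q_1$ meets $\frac54Q_2$. If $\ell(Q_2)\leq\ell(Q_1)/8$, then $3\widehat Q_2\subset3Q_1$, which contradicts the maximality of $Q_2$. So the two sides are comparable, and the squares $\frac54Q$ have bounded overlap. Let $\psi_Q$ be a rescaling of a fixed bump function, equal to $1$ on $Q$ and supported in $\frac54Q$. Order the family and take $\rho_Q:=\psi_Q\prod_{Q'<Q}(1-\psi_{Q'})$.
\end{proof}

For $t\geq0$, define
\[
Z_n^A(t):=\sup_{\sigma}\sum_{Q\in\Wc_n(\sigma)}\ell(Q)^t,\qquad\Pi^+(t):=\lim_{n\to\infty}\frac1n\log Z_n^1(t),
\]
where the supremum is over the discs in $W_A$. The limit exists by Lemma \ref{l:whitney}(ii), and it is non-negative, as constant discs in $K$ show. Let $\Pi^-$ be the corresponding function for $f^{-1}$, and put $\Pi:=\max(\Pi^+,\Pi^-)$.

If $A=d^k$ and $Q\in\Wc_{2k}(\sigma)$, then $f^k\circ\sigma\circ\varphi_Q$ is a disc in $W_1$. It follows that $Z^A_{n+2k}(t)\leq Z^A_{2k}(t)Z_n^1(t)$. Hence, for every $A$,
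\begin{equation}\label{e:ZA}
\limsup_{n\to\infty}\frac1n\log Z_n^A(t)\leq\Pi(t).
\end{equation}

\begin{proposition}\label{p:pressure}
We have $\Pi(t)\leq\max(P(t),0)$ for all $t\geq0$. Moreover, as $t\to0$, we have $\Pi(t)\leq\log d-t\chi_\mu+o(t)$.
\end{proposition}

By symmetry, it is enough to consider $\Pi^+$. We take $A=1$ in the rest of this section. The discs in $W_1$ form a compact metrizable space for locally uniform convergence, and each $\Wc_n(\sigma)$ takes finitely many values. Let $Y$ be the closure of the set of all pairs $(\sigma,(\Wc_n(\sigma))_{n\geq1})$ in the product of these compact spaces. We write a point of $Y$ as $y=(\sigma,(\Wc_n(y))_{n\geq1})$. The families $\Wc_n(y)$ are nested and consist of squares with disjoint interiors. They still satisfy Lemma \ref{l:whitney}(iii), which is a closed condition.

For $Q\in\Wc_1(y)$, let $y_Q$ be given by the disc $f\circ\sigma\circ\varphi_Q$ and the families $\{\varphi_Q^{-1}(Q'):Q'\in\Wc_{n+1}(y),\ Q'\subset Q\}$. The map $(y,Q)\mapsto y_Q$ is continuous, and it takes values in $Y$ by Lemma \ref{l:whitney}(ii).

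Let $\mathcal M$ be the compact set of probability measures $\mm$ on $\{(y,Q):Q\in\Wc_1(y)\}$ under which $y$ and $y_Q$ have the same law. Denoting conditional entropy by $H(\cdot\,|\,\cdot)$, define
\[
\sH(\mm):=H(Q\,|\,y),\qquad\sL(\mm):=-\int\log\ell(Q)\,\dd\mm .
\]
The function $\sL$ is continuous. The function $\sH$ is concave and upper semicontinuous on the set of all probability measures. Indeed, it is the infimum of $-\int\log\pi(y,Q)\,\dd\mm$ over the continuous functions $\pi>0$ with $\sum_Q\pi(y,Q)=1$.

Each $\mm\in\mathcal M$ defines a stationary Markov chain $(y_j,Q_j)_{j\geq0}$: we draw $Q_j$ from the conditional law of $Q$ given $y=y_j$, and set $y_{j+1}:=(y_j)_{Q_j}$. We call $\mm$ \emph{ergodic} if this chain is ergodic. The ergodic decomposition of a stationary law keeps the transition probabilities fixed. So $\sH(\mm)$ and $\sL(\mm)$ are the averages of their values on the ergodic components of $\mm$.

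\begin{lemma}\label{l:chain}
If $\mm\in\mathcal M$ is ergodic and $\sH(\mm)>0$, then there is a saddle measure $\nu$ with $h_\nu\geq\sH(\mm)$ and $\chi_\nu^+=\sL(\mm)$.
\end{lemma}

\begin{proof}
We have $\sL(\mm)>0$, since otherwise $Q=\Sq$ almost surely. Let $\sigma_j$ be the disc of $y_j$, and let
\[
S_n:=\varphi_{Q_0}\circ\dots\circ\varphi_{Q_{n-1}}(\Sq)\in\Wc_n(y_0).
\]
Given $y_0$, the square $S_n$ determines $Q_0,\dots,Q_{n-1}$. By Birkhoff's theorem, almost surely
\begin{equation}\label{e:birkhoff}
\tfrac1n\log\ell(S_n)\to-\sL(\mm)\qquad\text{and}\qquad\tfrac1n\log\mathrm{Prob}(S_n\,|\,y_0)\to-\sH(\mm).
\end{equation}
So the $S_n$ shrink to a point $u_0$. Define $u_j$ in the same way from the shifted chain, and put $x_j:=\sigma_j(u_j)$. Then $x_{j+1}=f(x_j)$, and the law $\nu$ of $x_0$ is invariant and ergodic.

We need two consequences of the construction. First, $\sigma_0$ is almost surely non-constant, by Lemma \ref{l:whitney}(iii). Second, given $y_0$, a point of $\Sq$ is the limit of at most four sequences $(S_n)$.

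\medskip

We now estimate $h_\nu$. Let $\mathcal P$ be a finite partition of $K$. The chain rule and stationarity give, for $k,l\geq1$,
\[
kl\,\sH(\mm)=H(S_{kl}\,|\,y_0)\leq H\big(\mathcal P(x_0),\dots,\mathcal P(x_{kl-1})\big)+l\,H\big(S_k\,|\,y_0,\mathcal P(x_0)\big).
\]
Divide by $kl$, let $l\to\infty$, and then let $\mathcal P$ increase to the partition into points. We get
\[
\sH(\mm)\leq h_\nu+\tfrac1kH(S_k\,|\,y_0,x_0).
\]
The fibres of $\sigma_0$ are countable. So, given $(y_0,x_0)$, only countably many sequences $(S_n)$ can occur, and finitely many of them carry all but an arbitrarily small part of the conditional probability. As $S_k$ takes at most $C^k$ values, dominated convergence gives $\frac1kH(S_k\,|\,y_0,x_0)\to0$. Thus $h_\nu\geq\sH(\mm)>0$. By Ruelle's inequality for $f$ and $f^{-1}$, $\nu$ is a saddle measure.

\medskip

By the second limit in \eqref{e:birkhoff}, the conditional law of $u_0$ given $y_0$ has no atoms. Since $\sigma_0'$ has countably many zeros, $\sigma_0'(u_0)\neq0$ almost surely. By stationarity, $\frac1n\log\|\sigma_n'(u_n)\|\to0$ in probability. On the other hand,
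\[
\sigma_n'(u_n)=\ell(S_n)\,Df^n(x_0)\,\sigma_0'(u_0).
\]
By \eqref{e:birkhoff} and Oseledets' theorem, $\sL(\mm)$ is a Lyapunov exponent of $\nu$. Being positive, it is $\chi_\nu^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pressure}]
For each $n$, choose a disc $\sigma$ such that $Z:=\sum_{S\in\Wc_n(\sigma)}\ell(S)^t\geq Z_n^1(t)/2$. Draw $S\in\Wc_n(\sigma)$ with probability $\ell(S)^t/Z$. By Lemma \ref{l:whitney}(ii), $S$ corresponds to a path $(y_j,Q_j)_{0\leq j<n}$ starting from the point of $Y$ defined by $\sigma$. Let $\mm_n$ be the average of the laws of the pairs $(y_j,Q_j)$. As $y_j$ is a function of $Q_0,\dots,Q_{j-1}$, we have
\[
\log Z=H(S)+t\,\mathbb E\log\ell(S)\leq\sum_{j<n}\big(H(Q_j\,|\,y_j)+t\,\mathbb E\log\ell(Q_j)\big)\leq n\big(\sH(\mm_n)-t\,\sL(\mm_n)\big).
\]
Any limit $\mm^t$ of a subsequence of $(\mm_n)$ belongs to $\mathcal M$, and by semicontinuity
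\begin{equation}\label{e:var}
\Pi^+(t)\leq\sH(\mm^t)-t\,\sL(\mm^t).
\end{equation}
On an ergodic component, $\sH-t\sL$ is at most $0$ if $\sH=0$, and at most $P(t)$ otherwise, by Lemma \ref{l:chain}. This proves the first assertion.

Lemma \ref{l:chain} also shows that $\sH\leq\log d$ on $\mathcal M$. Suppose that $\Pi^+(t)\geq\log d-ct$ along a sequence $t\to0$. By \eqref{e:var}, we have $\sL(\mm^t)\leq c$ and $\sH(\mm^t)\to\log d$ along this sequence. A cluster value $\mm$ thus satisfies $\sL(\mm)\leq c$ and $\sH(\mm)=\log d$. Almost every ergodic component of $\mm$ has $\sH=\log d$. The associated saddle measure is then $\mu$, by uniqueness of the measure of maximal entropy. Hence $c\geq\sL(\mm)=\chi^+_\mu\geq\chi_\mu$, and the second assertion follows.
\end{proof}

\section{Upper bound for the mixing rate of all orders}\label{s:upper}

Throughout this section, $\gamma\in(0,1)\cup(1,2)$. Given a disc $\sigma$ and a continuous function $\phi$ with compact support in $\Sigma$, we define a $(1,1)$-current by $\langle\sigma_*\phi,\Phi\rangle:=\int\phi\,\sigma^*\Phi$. We call it a \emph{$\gamma$-atom in $W$} if $\sigma$ is a disc in $W$, $\supp\phi\subset\frac12\Sq$ and $\|\phi\|_{\Cc^\gamma}\leq1$. We define \emph{$2$-atoms} in the same way with the $\Cc^2$ norm.

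If $\phi$ is only supported in $2\Sq$, a fixed partition of unity writes $\sigma_*\phi$ as a linear combination of atoms in $W$. The sum of the absolute values of the coefficients is $\lesssim\|\phi\|_{\Cc^\gamma}$ (resp.\ $\lesssim\|\phi\|_{\Cc^2}$). We will use this without further mention.

For $\alpha=\sigma_*\phi$, we set
\[
\langle\alpha,T_\pm\rangle:=\lim_{k\to\infty}\langle\alpha,\ddc G_k^\pm\rangle=\int\phi\,\ddc(G^\pm\circ\sigma).
\]
This is uniformly bounded for atoms in a compact set. So $I_n(\alpha,\beta)$ makes sense when one argument is a combination of atoms and the other is a continuous form with compact support. We also have $I_n(\alpha,\beta)=I_{n-m}((f^m)_*\alpha,\beta)$ for $m\leq n$.

Fix a smooth radial probability density $k$ supported in $\D$, and put $k_r:=r^{-2}k(\cdot/r)$ for $0<r\leq1/2$. We denote by $\alpha^r$ the convolution of $\alpha$ with $k_r(z)k_r(w)$. If $\alpha$ is an atom, then $\alpha^r$ is a smooth form and an average of atoms.

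\begin{lemma}\label{l:atoms}
Let $W$ be a compact set.
\begin{enumerate}
\item[{\rm (i)}] There is $b\geq1$, depending only on $f$ and $W$, such that $|I_n(\alpha-\alpha^{r'},\beta^r)|\lesssim1$ with $r':=(re^{-n})^b$, for all $2$-atoms $\alpha$ and all $\gamma$-atoms $\beta$ in $W$.
\item[{\rm (ii)}] For every $\eps>0$, we have $|I_n(\alpha,\beta^r)|\lesssim e^{\eps n}r^{-\eps}$ for all $2$-atoms $\alpha,\beta$ in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\|\beta^r\|_{\Cc^1}\lesssim r^{-5}$, so \eqref{e:crude} gives $|\langle\alpha-\alpha^{r'},(f^n)^*\beta^r\rangle|\lesssim r'C^nr^{-5}$. As $\ddc\alpha$ has bounded mass and $G^+$ is locally H\"older continuous, $|\langle\alpha-\alpha^{r'},T_+\rangle|$ is bounded by a constant times a positive power of $r'$. It is enough to take $b$ large.

(ii) By (i) and Proposition \ref{p:smooth}, in which $s$ can be taken arbitrarily small, it suffices to show that
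\begin{equation}\label{e:normatom}
\|\beta^r\|_*\lesssim r^{-2s}\log^2(1/r)
\end{equation}
for every $2$-atom $\beta=\sigma_*\phi$ in $W$. Write $\sigma=(\sigma_1,\sigma_2)$; integrals over $\Sq$ are with respect to area. For $t\in\C$ and $0<\rho\leq1/2$, the subharmonic function $\log(|\sigma_j-t|^2+\rho^2)$ has oscillation $\lesssim\log(1/\rho)$ on $\Sigma$. Hence its Laplacian has mass $\lesssim\log(1/\rho)$ on $\Sq$. This Laplacian is at least $|\sigma_j'|^2/\rho^2$ where $|\sigma_j-t|\leq\rho$, so
\begin{equation}\label{e:jensen}
\int_{\Sq\cap\{|\sigma_j-t|\leq\rho\}}|\sigma_j'|^2\lesssim\rho^2\log(1/\rho).
\end{equation}
Summing over dyadic values of $\rho$, we get
\[
(|\cdot|^{-2}*|\beta^r|)(x)\lesssim\int_\Sq\frac{\|\sigma'\|^2}{\|x-\sigma\|^2+r^2}\lesssim\log^2(1/r).
\]

Consider now the functions $\lambda,\eta,\eta'$ attached to $\beta^r$. Since $\ddc\beta$ has bounded mass, $\|\lambda\|_p\lesssim\|k_r\|^2_{L^p(\C)}\lesssim r^{-2s}$. Up to a constant factor,
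\[
\eta(z,w)=\int_\Sq\frac{\partial\phi}{\partial u}\,\overline{\sigma_2'}\;(Ck_r)(z-\sigma_1)\,k_r(w-\sigma_2),
\]
where the Cauchy transform $Ck_r$ has norm $\lesssim r^{-s}$ in $L^{p^*}(\C)$. The inequalities of Minkowski and Cauchy--Schwarz, together with \eqref{e:jensen}, give
\[
\|\eta(\cdot,w)\|^2_{L^{p^*}(\C)}\lesssim r^{-2s}\Big(\int_\Sq|\sigma_2'|\,k_r(w-\sigma_2)\Big)^2\lesssim r^{-2s}\log(1/r)\int_\Sq k_r(w-\sigma_2).
\]
As a function of $w$, the last integral has norm $\lesssim r^{-2s}$ in $L^{p^*/2}(\C)$. Hence $\|\eta\|_{p^*}\lesssim r^{-2s}\log(1/r)$. The same holds for $\eta'$, and \eqref{e:normatom} follows.
\end{proof}

The next lemma is where the pressure enters. Let $A$ be a power of $d$ and $\beta$ a smooth $(1,1)$-form with compact support in $\{G^+<A/2\}$. Denote by $J_n^\gamma$ and $J_n^2$ the suprema of $|I_n(\alpha,\beta)|$ over the $\gamma$-atoms, respectively the $2$-atoms, $\alpha$ in $W_A$.

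\begin{lemma}\label{l:LY}
Let $\Theta>e^{\Pi(\gamma)}$. There are $m\geq1$ and $C>0$, independent of $\beta$, such that
\[
J_n^\gamma\leq\Theta^mJ^\gamma_{n-m}+CJ_n^2\quad\text{for all }n\geq m.
\]
\end{lemma}

\begin{proof}
Let $m\geq1$ and let $\sigma_*\phi$ be a $\gamma$-atom in $W_A$. Regularizing $\phi$ at a small scale which depends only on $m$, we write $\phi=\phi_1+\phi_2$, where both functions are supported in $\Sq$ and
\[
\|\phi_1\|_{\Cc^2}\leq C_m,\qquad\|\phi_2\|_{\Cc^\gamma}\lesssim1,\qquad\|\phi_2\|_{\Cc^{\lfloor\gamma\rfloor}}\leq\ell_m^\gamma .
\]
We have $|I_n(\sigma_*\phi_1,\beta)|\lesssim C_mJ_n^2$. Next, with the functions $\rho_Q$ of Lemma \ref{l:whitney}(iv),
\[
(f^m)_*\sigma_*\phi_2=\sum_{Q\in\Wc_m(\sigma)}(f^m\circ\sigma\circ\varphi_Q)_*\big((\rho_Q\phi_2)\circ\varphi_Q\big)+(f^m\circ\sigma)_*\Big(\big(1-\textstyle\sum_Q\rho_Q\big)\phi_2\Big).
\]
The last term is supported in $\{G^+\geq A/2\}$, where both $T_+$ and $(f^{n-m})^*\beta$ vanish. So it does not contribute to $I_{n-m}(\cdot,\beta)$.

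The other terms come from discs in $W_A$. Since $\ell(Q)\geq\ell_m$, the bounds on $\phi_2$ give $\|(\rho_Q\phi_2)\circ\varphi_Q\|_{\Cc^\gamma}\lesssim\ell(Q)^\gamma$, with a constant independent of $m$. Therefore
\[
|I_n(\sigma_*\phi_2,\beta)|\leq C_0Z_m^A(\gamma)J^\gamma_{n-m},
\]
with $C_0$ independent of $m$. By \eqref{e:ZA}, we can choose $m$ such that $C_0Z_m^A(\gamma)\leq\Theta^m$.
\end{proof}

\begin{proposition}\label{p:atoms}
Let $W$ be a compact set, $\Theta>e^{\Pi(\gamma)}$ and $\eps>0$. Then $|I_n(\alpha^r,\beta)|\lesssim\Theta^nr^{-\eps}$ for all $\gamma$-atoms $\alpha,\beta$ in $W$, all $n\geq0$ and all $0<r\leq1/2$.
\end{proposition}

\begin{proof}
Recall that $\Theta>1$, so we can assume that $e^\eps<\Theta$. Fix a smooth function $\phi_0\geq0$, supported in $\Sq$ and equal to $1$ on $\frac12\Sq$. Every $\gamma$-atom $\sigma_*\phi$ lies between $-\sigma_*\phi_0$ and $\sigma_*\phi_0$. By positivity, Lemma \ref{l:atoms}(ii) and its counterpart for $f^{-1}$ imply that
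\begin{equation}\label{e:initial}
|I_n(\alpha,\beta^r)|+|I_n(\alpha^r,\beta)|\leq C_n\,r^{-\eps}
\end{equation}
for all $\gamma$-atoms $\alpha,\beta$ in a given compact set.

Let $\beta$ be a $2$-atom in $W$. We apply Lemma \ref{l:LY} to $\beta^r$, with $A$ large and depending only on $W$. Lemma \ref{l:atoms}(ii) gives $J_n^2\lesssim e^{\eps n}r^{-\eps}$, and \eqref{e:initial} gives $J_n^\gamma\lesssim r^{-\eps}$ for $n<m$. By induction,
\begin{equation}\label{e:half}
|I_n(\alpha,\beta^r)|\lesssim\Theta^nr^{-\eps}\quad\text{for $\gamma$-atoms $\alpha$ and $2$-atoms $\beta$ in $W$.}
\end{equation}

We now move the regularization to $\alpha$. By Lemma \ref{l:atoms}(i) for $f^{-1}$, we have $I_n(\alpha^r,\beta)=I_n(\alpha^r,\beta^{r'})+O(1)$ with $r'=(re^{-n})^b$. The form $\alpha^r$ is an average of $\gamma$-atoms in a neighbourhood of $W$. The estimate \eqref{e:half} holds for all $W$, $\Theta$ and $\eps$, and $b$ does not depend on $\Theta$ or $\eps$. Applying it with smaller values of $\Theta$ and $\eps$, we obtain
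\[
|I_n(\alpha^r,\beta)|\lesssim\Theta^nr^{-\eps}\quad\text{for $\gamma$-atoms $\alpha$ and $2$-atoms $\beta$ in $W$.}
\]
Again, this holds for all $W$, $\Theta$ and $\eps$.

Finally, we apply Lemma \ref{l:LY} to $f^{-1}$ and the smooth form $\alpha^r$. The last estimate bounds $J_n^2$, and \eqref{e:initial} bounds $J_n^\gamma$ for $n<m$. Induction gives $J_n^\gamma\lesssim(n+1)\Theta^nr^{-\eps}$. The factor $n+1$ is absorbed by starting from a smaller $\Theta$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:main}]
Since $h_\nu\leq 2\chi_\nu$, Proposition \ref{p:pressure} gives $\Pi(\gamma)<\log d$. Fix $\theta$ with $e^{\Pi(\gamma)}/d<\theta<1$. We can assume that the $g_j$ are supported in the interior of a fixed ball $W$ containing $K$, and that $\|g_j\|_{\Cc^\gamma}\leq1$.

We cut the product at a \emph{largest} gap $n:=n_{i+1}-n_i$, which we can assume to be positive. Put
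\[
g:=\prod_{j\leq i}g_j\circ f^{n_j-n_i},\qquad h:=\prod_{j>i}g_j\circ f^{n_j-n_{i+1}}.
\]
We will show that
\begin{equation}\label{e:cluster}
|\langle\mu,g\,(h\circ f^n)\rangle-\langle\mu,g\rangle\langle\mu,h\rangle|\lesssim\theta^n .
\end{equation}
An induction on $\kappa$, applied to $\langle\mu,g\rangle$ and $\langle\mu,h\rangle$, then gives
\begin{equation}\label{e:upper}
\theta_\kappa(\gamma)\leq e^{\Pi(\gamma)}/d .
\end{equation}
By Proposition \ref{p:pressure}, this proves the upper bound for $\gamma\in(0,1)\cup(1,2)$. The other values of $\gamma$ follow because $\theta_\kappa$ is non-increasing, $P$ is continuous and $P(2)\leq0$.

\medskip

Let $\gamma':=\min(\gamma,1)$. As $n_\kappa\leq\kappa n$, \eqref{e:crude} shows that $g$, $h$ and $g\,(h\circ f^n)$ have $\Cc^{\gamma'}$ norms $\lesssim C^n$, with $C$ depending on $\kappa$. Let $M:=b_1n$, where $b_1\geq\kappa$ is a large integer, and set
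\[
\alpha:=g\,\ddc G_M^-,\qquad\beta:=h\,\ddc G_M^+ .
\]
Then
\[
d^{-n}I_n(\alpha,\beta)=\langle\ddc G_{M+n}^+\wedge\ddc G_M^-,\,g\,(h\circ f^n)\rangle-\langle T_+\wedge\ddc G_M^-,g\rangle\,\langle\ddc G_M^+\wedge T_-,h\rangle .
\]
The three measures appearing here have bounded mass on $W$. By \eqref{e:green} and integration by parts, they differ from $\mu$ by $O(d^{-M})$ on the unit ball of $\Cc^2$ functions supported near $W$. By regularization, they differ from $\mu$ by $O(d^{-M\gamma'/2})$ on the unit ball of $\Cc^{\gamma'}$ functions supported in $W$. For $b_1$ large, $d^{-n}I_n(\alpha,\beta)$ is thus within $O(d^{-n})$ of the difference in \eqref{e:cluster}.

For $x\in W$, the point $f^{\pm M}(x)$ can lie in $\supp\Omega_\pm$ only if it lies in $B$, where $B\supset W$. So \eqref{e:crude} also bounds the $\Cc^{\gamma'}$ norms of $\alpha$, $\beta$ and $(f^n)^*\beta$ near $W$ by $C^M$, for a suitable $C$. We can therefore fix $b_2$ such that
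\[
|I_n(\alpha-\alpha^r,\beta)|\lesssim1\quad\text{for }r:=e^{-b_2n}.
\]

It remains to decompose $\alpha$ and $\beta$ into atoms. The form $\alpha$ is an average, over $t\in\overline\D$, of the currents
\[
\alpha_t:=d^{-M}g\,(f^M)_*[w=t].
\]
The points of the line $\{w=t\}$ that $f^M$ sends into $W$ satisfy $G^+\leq\max_WG^+$. So they lie in $\sigma_t(\Sq)$, where $\sigma_t(u):=(R'u,t)$ and $R'$ depends only on $W$. Choose $A$ such that the $\sigma_t$ are discs in $W_A$ and $W\subset W_{A/2}$. The corresponding parameters $u$ then belong to $E_M(\sigma_t)$, and
\[
\alpha_t=d^{-M}\sum_{Q\in\Wc_M(\sigma_t)}(\sigma_{t,Q})_*\big((\rho_Q\circ\varphi_Q)(g\circ\sigma_{t,Q})\big),\qquad\sigma_{t,Q}:=f^M\circ\sigma_t\circ\varphi_Q .
\]
Since $n_i\leq M$, Lemma \ref{l:whitney}(ii) shows that all the maps $f^{n_j-n_i}\circ\sigma_{t,Q}$ with $j\leq i$ are discs in $W_A$. By Cauchy's estimates, $g\circ\sigma_{t,Q}$ has bounded $\Cc^\gamma$ norm on $2\Sq$.

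Thus $\alpha_t$ is a combination of $\gamma$-atoms in $W_A$. By \eqref{e:ZA} and Proposition \ref{p:pressure}, the sum of the absolute values of its coefficients is $\lesssim d^{-M}Z_M^A(0)\lesssim e^{\eps M}$, for any $\eps>0$. The same applies to $\beta$, with $f^{-1}$ instead of $f$. Proposition \ref{p:atoms} now gives
\[
|I_n(\alpha^r,\beta)|\lesssim e^{\eps(2b_1+b_2)n}\,\Theta^n
\]
for all $\eps>0$ and $\Theta>e^{\Pi(\gamma)}$. As $b_1$ and $b_2$ do not depend on $\eps$ or $\Theta$, we obtain \eqref{e:cluster}.
\end{proof}

\section{Lower bound for the mixing rate and further remarks}\label{s:lower}

We first show that $\mu$ gives mass at least a constant times $d^{-n}$ to the orbits which follow, for $n$ steps, a typical orbit of a given saddle measure.

\begin{lemma}\label{l:tubes}
Let $\nu$ be a saddle measure and $\eps,\rho>0$. There are $c>0$ and a set $\Lambda\subset K$ with $\nu(\Lambda)\geq3/4$ and the following property. For $n$ large and $x\in\Lambda\cap f^{-n}(\Lambda)$, there is an open set $X_{x,n}$ such that $\mu(X_{x,n})\geq c\,d^{-n}$ and
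\[
\max_{0\leq j\leq n}\|f^j(y)-f^j(x)\|<\rho\quad\text{whenever}\quad\operatorname{dist}(y,X_{x,n})\leq r_n:=c\,e^{-n(\chi^+_\nu+\eps)}.
\]
\end{lemma}

\begin{proof}
Let $\eps'>0$ be small with respect to $\eps$ and to the exponents of $\nu$. We use Pesin charts \cite{KM95}, rescaled to unit size; they can be taken complex affine because the Oseledets spaces are complex lines. We obtain a measurable family of affine isomorphisms $\Psi_x$, defined for $\nu$-almost every $x$, such that $\Psi_x(0)=x$ and $\Psi_x(\D^2)$ lies in the ball of radius $\rho$ around $x$. Moreover, on $\D^2$ with the maximum norm,
\[
f_x:=\Psi_{f(x)}^{-1}\circ f\circ\Psi_x=\operatorname{diag}(a_x,b_x)+R_x,\qquad R_x(0)=0,\quad\|DR_x\|\leq\eps',
\]
where $\log|a_x|$ and $\log|b_x|$ are within $\eps'$ of $\chi_\nu^+$ and $\chi^-_\nu$.

Given $(\xi,\eta)\in\D^2$, there is a unique orbit $(\xi_j,\eta_j)_{0\leq j\leq n}$ in $\D^2$ of the maps $f_x,f_{f(x)},\dots$ with $\xi_n=\xi$ and $\eta_0=\eta$. Indeed, writing $a_j,b_j,R_j$ for the data at $f^j(x)$, it is the fixed point of the contraction
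\[
\xi_j\leftarrow a_j^{-1}\big(\xi_{j+1}-R_j^{(1)}(\xi_j,\eta_j)\big),\qquad\eta_{j+1}\leftarrow b_j\eta_j+R_j^{(2)}(\xi_j,\eta_j).
\]
This orbit depends holomorphically on $(\xi,\eta)$, and its points have norm at most $\max(|\xi|,|\eta|)$. The map $\Gamma_{x,n}(\xi,\eta):=\Psi_x(\xi_0,\eta_0)$ is holomorphic and injective. We set $X_{x,n}:=\Gamma_{x,n}(\frac12\D^2)$.

The difference of two orbits with the same $\eta_0$ stays in the cone $\{|\eta|\leq|\xi|\}$ and grows exponentially. The difference of two orbits with the same $\xi_n$ stays in the opposite cone and decays exponentially. Hence there are $\lambda<1$ and holomorphic maps $\tau_x^s,\tau_x^u$ on $\D$, namely the local stable and unstable manifolds of $x$, such that
\[
\Gamma_{x,n}(\xi,\eta)=\tau_x^s(\eta)+O(\lambda^n),\qquad f^n\circ\Gamma_{x,n}(\xi,\eta)=\tau^u_{f^n(x)}(\xi)+O(\lambda^n),
\]
uniformly in $x,\xi,\eta$. On the other hand,
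\[
d^n\,\Gamma_{x,n}^*\mu=\ddc(G^+\circ f^n\circ\Gamma_{x,n})\wedge\ddc(G^-\circ\Gamma_{x,n}).
\]
Let $0\leq\psi\leq1$ be smooth, supported in $\frac12\D$ and positive at $0$. We test the last identity against $\psi(\xi)\psi(\eta)$ and use the Chern--Levine--Nirenberg inequality. This gives, uniformly in $x$,
\[
d^n\mu(X_{x,n})\geq m^u(f^n(x))\,m^s(x)-o(1),
\]
where $m^u(x):=\int\psi\,\ddc(G^+\circ\tau_x^u)$ and $m^s(x):=\int\psi\,\ddc(G^-\circ\tau_x^s)$.

We claim that $m^u>0$ almost everywhere. If $m^u(x)=0$, the non-negative function $G^+\circ\tau_x^u$ is harmonic near $0$ and vanishes at $0$, so it vanishes near $0$. The maps $f^n\circ\tau_x^u$, $n\geq0$, are then uniformly bounded near $0$. This contradicts the exponential growth of their derivatives at $0$. Likewise, $m^s>0$ almost everywhere.

Choose $\Lambda$ on which $m^u$ and $m^s$ are bounded below and $\|D\Psi_x^{-1}\|$ is bounded above. This gives the bound on $\mu(X_{x,n})$. In the charts, the orbits of the points of $X_{x,n}$ stay in $\frac12\D^2$ up to time $n$, and the maps $f_x$ are $e^{\chi^+_\nu+\eps}$-Lipschitz. So, for $c$ small, the orbits starting within distance $r_n$ of $X_{x,n}$ stay in the charts up to time $n$.
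\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
Taking $g_2=\dots=g_\kappa=1$ and $n_j=jn$, we see that $\theta_\kappa\geq\theta_1$. The rate $\theta_1$ is the same for $f$ and $f^{-1}$. So it is enough to show that
\begin{equation}\label{e:lower}
\theta_1(\gamma)\geq d^{-1}e^{h_\nu-\gamma\chi_\nu^+}
\end{equation}
for every saddle measure $\nu$ and every $\gamma>0$.

Fix $\eps>0$ and take $\rho$ small. As $\mu$ has no atoms, all balls of radius $3\rho$ have $\mu$-measure at most $1/2$. By the Brin--Katok theorem \cite{BK83}, we can shrink the set $\Lambda$ of Lemma \ref{l:tubes}, keeping $\nu(\Lambda)\geq2/3$, so that for $x\in\Lambda$ and $n$ large
\[
\nu\Big\{y:\max_{0\leq j\leq n}\|f^j(y)-f^j(x)\|\leq2\rho\Big\}\leq e^{-n(h_\nu-\eps)}.
\]

Cover $K$ by finitely many balls of radius $\rho$. For each $n$, one of them, say $B_0$, satisfies $\nu(\Lambda\cap f^{-n}(\Lambda\cap B_0))\gtrsim1$. A maximal $(n,2\rho)$-separated subset of $\Lambda\cap f^{-n}(\Lambda\cap B_0)$ has $\gtrsim e^{n(h_\nu-\eps)}$ points. The corresponding sets $X_{x,n}$ are disjoint, so their union $X$ satisfies
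\[
\mu(X)\gtrsim d^{-n}e^{n(h_\nu-\eps)}.
\]

Let $0\leq\psi\leq1$ be smooth, equal to $1$ on $2B_0$ and supported in $3B_0$, and put $h:=\psi-\langle\mu,\psi\rangle$. Then $\langle\mu,h\rangle=0$, and $h\geq1/2$ on $2B_0$. Only finitely many such functions $h$ occur as $n$ varies. By convolution, we find a smooth function $g\geq0$, equal to $1$ on $X$ and supported within distance $r_n$ of $X$, with $\|g\|_{\Cc^\gamma}\lesssim r_n^{-\gamma}$. By Lemma \ref{l:tubes}, $f^n(\supp g)\subset2B_0$. Hence
\[
\frac{\langle\mu,g\,(h\circ f^n)\rangle}{\|g\|_{\Cc^\gamma}\|h\|_{\Cc^\gamma}}\gtrsim r_n^\gamma\,\mu(X)\gtrsim d^{-n}e^{n(h_\nu-\gamma\chi_\nu^+-(1+\gamma)\eps)}.
\]
Since $\eps$ is arbitrary, \eqref{e:lower} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:strict}]
By the lower bound, \eqref{e:upper} and Proposition \ref{p:pressure}, we have, as $\gamma\to0$,
\[
\log d-\gamma\chi_\mu\leq P(\gamma)\leq\log(d\,\theta_\kappa(\gamma))\leq\Pi(\gamma)\leq\log d-\gamma\chi_\mu+o(\gamma).
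\]
This is the second assertion. The convex function $\max(P,0)$ equals $\log d$ at $0$ and vanishes at $2$. Its slope at $0$ is $-\chi_\mu\leq-\log d$, while the slope of its chord over $[0,2]$ is $-\frac12\log d$. So it is strictly below this chord on $(0,2)$, which gives the first assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:floor}]
Let $q(z)=z^2+c$ with $c\neq0$ small. Its Julia set $J$ is close to the unit circle, and it has an attracting fixed point $z_*\neq0$ close to $0$. Let $\mu_q$ be the equilibrium measure of $q$ and put $g(z):=\log|z-z_*|$. We have
\[
\frac12\sum_{q(z')=z}g(z')=\frac12\,g(z).
\]
Hence $\langle\mu_q,g\rangle=0$ and $\langle\mu_q,g\,(g\circ q^n)\rangle=2^{-n}\langle\mu_q,g^2\rangle$. The last integral is positive. Indeed, $J$ is infinite and symmetric about $0$, so it is not contained in a circle centred at $z_*$.

Consider $f_a(z,w):=(q(z)-aw,z)$ for $|a|<a_0$, with $a_0$ small. We recall a construction from \cite{HO95}. Given a bi-infinite orbit $(z_j)$ of $q$ in $J$, let $q_j^{-1}$ be the local inverse of $q$ sending $z_{j+1}$ to $z_j$. By contraction, the system
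\[
z_j(a)=q_j^{-1}\big(z_{j+1}(a)+a\,z_{j-1}(a)\big),\qquad j\in\mathbb Z,
\]
has a unique solution with $\sup_j|z_j(a)-z_j|\lesssim|a|$, and it is holomorphic in $a$. For $a\neq0$, the map $(z_j)\mapsto(z_0(a),z_{-1}(a))$ is continuous and conjugates the shift to $f_a$. It is injective because the shift is expansive. So it sends the natural extension $\widehat\mu$ of $\mu_q$ to a measure of entropy $\log2$, which is the measure of maximal entropy $\mu_a$ of $f_a$.

By Lemma \ref{l:tubes} and ergodicity, every saddle measure $\nu$ of $f_a$ is carried by $\supp\mu_a$. There, the cone $\{|\dd w|\leq|\dd z|\}$ is invariant and expanded by a factor close to $2$. Also, $\chi_\nu=\chi_\nu^+$ because $|a|<1$. It follows that $e^{P(\gamma)}/2\leq2^{-\gamma}+\eps$ for $f_a$, provided that $c$ and $a_0$ are small enough.

\medskip

Let $F_j(a)$ be the principal logarithm of $(z_j(a)-z_*)/(z_j-z_*)$. For real $a$, we have
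\[
g(z_j(a))=g(z_j)+\tfrac12\big(F_j(a)+\overline{F_j(\bar a)}\big),
\]
and the right-hand side is holomorphic and uniformly bounded on $\{|a|<a_0\}$. So the covariances of $g(z_0(a))$ and $g(z_n(a))$ under $\widehat\mu$ extend to holomorphic functions $c_n(a)$ with $|c_n|\leq C$. For real $a\neq0$, they are correlations for $f_a$ of an observable which is smooth near $\supp\mu_a$. The subharmonic functions $u_n:=\frac1n\log|c_n/C|$ are non-positive, and $u_n(0)\to-\log2$.

Suppose that $\theta_1(\gamma)\leq\theta<1$ for all the maps $f_a$ with $a$ real and $0<|a|<a_0$. Then $\limsup u_n\leq\log\theta$ at these parameters. For non-real $a$, let $\omega(a)$ be the harmonic measure at $a$ of the diameter of the half-disc containing $a$. By Fatou's lemma, $\limsup u_n(a)\leq\omega(a)\log\theta$. The submean inequality and Fatou's lemma again give, for $0<t<a_0$,
\[
-\log2\leq\Big(\inf_{|a|=t}\omega(a)\Big)\log\theta .
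\]
Since $\omega(a)\to1$ as $a\to0$, we get $\theta\geq1/2$. Hence some $f_a$ satisfies $\theta_1(\gamma)\geq1/2-\eps$.
\end{proof}

\begin{remark}
The lower bound, \eqref{e:upper} and Proposition \ref{p:pressure} show that $\Pi=\max(P,0)$ on $(0,1)\cup(1,2)$. This is a variational principle for the sums $Z_n^1(t)$. It is analogous to the equality of pressures for rational maps due to Przytycki, Rivera-Letelier and Smirnov \cite{PRS04}.
\end{remark}

\begin{remark}
The estimate \eqref{e:cluster} involves the largest gap $n_{i+1}-n_i$. It is therefore stronger than the inequality in Definition \ref{d:rate}, since it remains effective when some of the times are close to each other.
\end{remark}

\begin{remark}\label{r:open}
When $P(\gamma)<0$, Theorem \ref{t:main} only places $\theta_\kappa(\gamma)$ in the interval $[e^{P(\gamma)}/d,\,1/d]$. For $\gamma>1$, Proposition \ref{p:floor} shows that the rate can be far from the left end of this interval and arbitrarily close to the right end. We do not know whether $\theta_\kappa(\gamma)=e^{P(\gamma)}/d$ always holds for $\delta<\gamma\leq1$. This range is empty when the Julia set is connected.
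\end{remark}

\begin{thebibliography}{99}

\bibitem{BT08} V. Baladi and M. Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. 469 (2008).

\bibitem{BLS93} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993).

\bibitem{BS91} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991).

\bibitem{BS92} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure}, Math. Ann. 294 (1992).

\bibitem{BS98} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VI: Connectivity of $J$}, Ann. of Math. 148 (1998).

\bibitem{BD} F. Bianchi and T.-C. Dinh, \emph{Every complex H\'enon map is exponentially mixing of all orders and satisfies the CLT}, arXiv:2301.13535.

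\bibitem{BK83} M. Brin and A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem{Bur24} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).

\bibitem{BCS22} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem{CI91} P. Collet and S. Isola, \emph{On the essential spectrum of the transfer operator for expanding Markov maps}, Comm. Math. Phys. 139 (1991).

\bibitem{CM10} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010); arXiv:0808.2614.

\bibitem{DDK} H. De Th\'elin, T.-C. Dinh and L. Kaufmann, \emph{Quantitative dynamics of complex H\'enon maps}, arXiv:2609.36105.

\bibitem{DV} H. De Th\'elin and G. Vigny, \emph{Exponential mixing of all orders and CLT for generic birational maps of $\mathbb P^k$}, arXiv:2402.01178.

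\bibitem{Din05} T.-C. Dinh, \emph{Decay of correlations for H\'enon maps}, Acta Math. 195 (2005).

\bibitem{FS05} J. E. Forn\ae ss and N. Sibony, \emph{Harmonic currents of finite energy and laminations}, Geom. Funct. Anal. 15 (2005).

\bibitem{FM89} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem{Fur08} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem{Gal} D. Galli, \emph{A cohomological approach to Ruelle--Pollicott resonances and speed of mixing of Anosov diffeomorphisms}, arXiv:2405.17045.

\bibitem{GL06} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem{GLa03} V. M. Gundlach and Yu. Latushkin, \emph{A sharp formula for the essential spectral radius of the Ruelle transfer operator on smooth and H\"older spaces}, Ergodic Theory Dynam. Systems 23 (2003).

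\bibitem{HO95} J. H. Hubbard and R. W. Oberste-Vorth, \emph{H\'enon mappings in the complex domain. II: Projective and inductive limits of polynomials}, in Real and complex dynamical systems, Kluwer, 1995.

\bibitem{KM95} A. Katok and L. Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A. Katok and B. Hasselblatt, Introduction to the modern theory of dynamical systems, Cambridge Univ. Press, 1995.

\bibitem{Mis76} M. Misiurewicz, \emph{A short proof of the variational principle for a $\mathbb Z_+^N$ action on a compact space}, Ast\'erisque 40 (1976).

\bibitem{PRS04} F. Przytycki, J. Rivera-Letelier and S. Smirnov, \emph{Equality of pressures for rational functions}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{Sib99} N. Sibony, \emph{Dynamique des applications rationnelles de $\mathbb P^k$}, Panor. Synth\`eses 8 (1999).

\bibitem{VW} M. Vergamini and H. Wu, \emph{Mixing and CLT for H\'enon--Sibony maps: plurisubharmonic observables}, arXiv:2407.15418.

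\bibitem{Yom87} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
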